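\documentclass[10pt]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\tr}{\operatorname{tr}}

\title[Embedded eigenvalues in dimensions two and three]{Sharp bounds for embedded eigenvalues of Schr\"odinger operators in dimensions two and three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For Schr\"odinger and Stark type operators on the half-line, the size of the perturbation at infinity limits the number of embedded eigenvalues. We prove bounds of this kind for $-\Delta+V$ on $\R^d$, $d\ge2$. For real $V=O(1/|x|)$ let $A=\limsup_{R\to\infty}\frac1{\log R}\int_{|x|<R}|V|^{(d+1)/2}$. The positive eigenvalues satisfy $\sum E_j^{(d+1)/2}\le CA^{d+1}$, and in dimension three $\sum E_j\le CA^2$. Conversely, any finite set of positive energies can be embedded with $A^2\le C\sum E_j$. The least $A$ that creates $N$ eigenvalues above a fixed positive energy is of order $N^{1/2}$ in dimension three, and of order $N^{1/3}$ in dimension two.
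\end{abstract}
\maketitle

\section{Introduction}

The Schr\"odinger operator $H=-\Delta+V$, with a bounded real potential tending to zero, has essential spectrum $[0,\infty)$. An oscillating potential of size $1/|x|$ can produce an eigenvalue inside this set \cite{vNW}, and slightly slower decay allows a dense set of them \cite{Na,Si}. At the critical rate, one wants to know how many eigenvalues a perturbation of given size can produce. On the half-line, Kiselev, Last and Simon proved the following.

\begin{theorem}\cite{KLS}\label{thmKLS}
Let $a=\limsup_{x\to\infty}x|V(x)|<\infty$. The energies $E_j>0$ for which $-u''+Vu=E_ju$ has a nonzero $L^2(\R^+)$ solution satisfy $\sum_jE_j\le a^2/2$.
\end{theorem}

Remling \cite{Re} showed that no smaller power of $E_j$ is summable in general. For the Stark type operators $-u''-x^\alpha u+qu$, $0<\alpha<2$, Liu \cite{L1} proved that $N$ eigenvalues require $\limsup x^{1-\alpha/2}|q|\ge(2-\alpha)\sqrt{N/2}$. In \cite{L2} he showed that the exponent $\frac12$ is sharp when $\alpha>\frac23$. See \cite{CLL} for recent work on discrete operators. All of these results are one-dimensional.

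In this paper $d\ge2$, and we write $x=(t,y)\in\R\times\R^{d-1}$. Here the classical results concern a single eigenvalue. Kato \cite{Ka} proved that every positive eigenvalue is at most $a^2$, where
\[
a=a(V)=\limsup_{|x|\to\infty}|x||V(x)|.
\]
The critical integrability exponent was found by Ionescu--Jerison and Koch--Tataru.

\begin{theorem}\label{thmKT}
\begin{enumerate}
\item \cite{KT} If $V\in L^{(d+1)/2}(\R^d)$, then $H$ has no positive eigenvalue.
\item \cite{IJ,FSi} There is a real $V$ for which $1$ is an eigenvalue of $H$ and
\begin{equation}\label{IJ}
|V(t,y)|\le C(1+|t|+|y|^2)^{-1}.
\end{equation}
\end{enumerate}
\end{theorem}

Under \eqref{IJ} the critical integral diverges at most logarithmically. We therefore measure the size of $V$ by
\[
A=A(V)=\limsup_{R\to\infty}\frac{1}{\log R}\int_{|x|<R}|V|^{\frac{d+1}{2}}dx .
\]
The two questions of \cite{L2} then have the following counterparts, where $V$ ranges over bounded real potentials with $a(V)<\infty$.

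{\bf Question 1:} What is the infimum $A_N$ of $A(V)$, given that $H$ has at least $N$ eigenvalues in $[1,\infty)$, counted with multiplicity?

{\bf Question 2:} What is the infimum of $A(V)$, given that prescribed distinct numbers $E_1,\dots,E_N>0$ are eigenvalues of $H$?

Our first result extends Theorem \ref{thmKLS} to higher dimensions.

\begin{theorem}\label{main1}
Let $d\ge2$, and let $V$ be bounded and real with $a,A<\infty$. The positive eigenvalues $E_j$ of $H$, repeated according to multiplicity, satisfy
\begin{equation}\label{b1}
\sum_jE_j^{\frac{d+1}{2}}\le C_dA^{d+1}.
\end{equation}
If $d=2$ or $d=3$, then also
\begin{equation}\label{b2}
\sum_jE_j\le C_d\,a^{\frac{3-d}{2}}A^{\frac{d+1}{2}}.
\end{equation}
In particular, in dimension three,
\[
\sum_jE_j\le C\Big(\limsup_{R\to\infty}\frac1{\log R}\int_{|x|<R}V^2dx\Big)^2 .
\]
\end{theorem}

The second result is a converse.

\begin{theorem}\label{main2}
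Let $d\ge2$. For any distinct $E_1,\dots,E_N>0$ there is a real $V$ satisfying \eqref{IJ} such that every $E_j$ is an eigenvalue of $H$ and
\[
A(V)\le C_d\Big(\sum_jE_j\Big)^{1/2}.
\]
If $d=2$ and $E_j=(1+j/N)^2$, one can arrange $A(V)\le CN^{1/3}$ and $a(V)\le CN$.
\end{theorem}

Together they answer Question 1 for $d=2,3$ and Question 2 for $d=3$, up to absolute constants.

\begin{corollary}
If $d=2$, then $A_N\asymp N^{1/3}$. If $d=3$, then $A_N\asymp N^{1/2}$, and for every choice of the energies the infimum in Question 2 is comparable to $(\sum_jE_j)^{1/2}$.
\end{corollary}

\begin{remark}
\begin{itemize}
\item The potentials of Theorem \ref{main2} lie in $L^r$ for all $r>\frac{d+1}2$. So the exponent in the definition of $A$ cannot be raised, and $\log R$ cannot be replaced by a function of faster growth. For $d=2$ they saturate both \eqref{b1} and \eqref{b2}.
\item Splitting at $|V|=R^{-2}$ shows that $A\le(d+1)\sup_{\lambda>0}\lambda^{(d+1)/2}|\{|V|>\lambda\}|$. Thus the eigenvalue sums are also bounded in terms of the weak $L^{(d+1)/2}$ norm.
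\item For $d\ge4$ our bounds do not match: we obtain $cN^{1/(d+1)}\le A_N\le CN^{1/2}$. The number $a$ does not appear in \eqref{b1}, but the proof uses its finiteness. We do not treat multidimensional Stark operators.
\end{itemize}
\end{remark}

Let us describe the proofs. In \cite{KLS,L1}, the Pr\"ufer amplitude at energy $k^2$ can decay only if the potential oscillates with frequency $2k$, and Bessel's inequality limits the number of such frequencies. In higher dimensions there are no Pr\"ufer variables, eigenvalues may be multiple, and the potential can scatter a wave in any direction. Moreover, the slowly varying part of $V$ acts on all energies at once, and it can confine waves to thin tubes where they are cheap to reflect.

We show that at suitable large scales only forward and backward scattering survive. This follows from Tao's bilinear restriction theorem \cite{Ta}; compare the role of antipodal caps in \cite{FLS}. The eigenfunctions then approximately solve a first order system, in which forward scattering preserves the norm and backward scattering sees only the frequencies of $V$ near the sphere of radius $2k$. The Pr\"ufer amplitude is replaced by a Gram determinant. We bound its decay by the Schatten estimate of Frank and Sabin \cite{FSa}, a Hilbert--Schmidt estimate, and a Christ--Kiselev decomposition \cite{CK}. Estimating changes of volume through inequalities for orthonormal functions is an idea from the theory of Lyapunov exponents \cite{Li}.

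For Theorem \ref{main2} we compress the example of Frank and Simon \cite{FSi} into a thin tube. We superpose Wigner--von Neumann terms as in \cite{Si}, with random phases as in \cite{Re,L2}. The $N$ approximate eigenfunctions are then made exact by a single correction of the potential, using a triangular structure in Fourier space.

\section{Preparations}

Throughout,
\[
n=d-1,\qquad p=\frac{d+1}{2},\qquad q=\frac{2(d+1)}{d-1},\qquad\text{so that}\quad \frac1p=1-\frac2q=\frac1{q'}-\frac1q .
\]
We write $\|\cdot\|$ for $L^2$ norms, $\fS^s$ for Schatten classes, and $D=-i\nabla$. For an energy $E=k^2$ with $k>0$, put $P=-\Delta-E$ and $S_k=\{|\xi|=k\}$.

Let $\cX g(x)=\int_{S_1}e^{ix\cdot\xi}g(\xi)d\sigma(\xi)$. We use two restriction theorems. The first is \cite[Theorem 2]{FSa}, which contains the Stein--Tomas inequality:
\begin{equation}\label{FS}
\big\|\cX^*|c|\cX\big\|_{\fS^{d+1}}\le C_d\|c\|_p,\qquad \|\cX g\|_q\le C_d\|g\| .
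\end{equation}
The second is Tao's bilinear estimate \cite{Ta}; see \cite{Le,Be} for general surfaces with positive principal curvatures. If $g_1,g_2$ are supported in compact sets $K_1,K_2\subset S_1$ with $K_1\cap(K_2\cup-K_2)=\emptyset$, then
\begin{equation}\label{Tao}
\|\cX g_1\cdot\cX g_2\|_r\le C(K_1,K_2,r)\|g_1\|\|g_2\|,\qquad r>\tfrac{d+2}{d}.
\end{equation}
(By splitting the $K_i$ and taking complex conjugates, this reduces to two disjoint caps in an open hemisphere.)

\begin{lemma}\label{obs}
Let $V$ be bounded with $|V|\le a_0/|x|$, and let $\mathcal U$ be a finite dimensional space of eigenfunctions with eigenvalue $E>0$. For every sufficiently large $\tau$ there is $C$ such that
\[
\int_{|x|<\rho}|x|^\tau|u|^2\le C\rho^\tau\int_{\rho<|x|<2\rho}|u|^2\qquad(u\in\mathcal U,\ \rho\ge2).
\]
\end{lemma}

\begin{proof}
For $v\in H^2$ with compact support in $\R^d\setminus\{0\}$ one has the Carleman inequality \cite[Proposition 14.7.1]{Ho}
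\[
2E\tau\int|x|^\tau|v|^2\le\int|x|^{\tau+2}|Pv|^2 .
\]
Take $v=\chi u$, where $\chi=1$ for $1\le|x|\le\frac54\rho$ and $\chi$ is supported in $\frac12\le|x|\le\frac32\rho$. Using interior elliptic estimates for the commutator terms, we get, for large $\tau$,
\[
(2E\tau-2a_0^2)\int_{1<|x|<\rho}|x|^\tau|u|^2\le C_1\|u\|^2+C_\tau\rho^\tau\int_{\rho<|x|<2\rho}|u|^2 ,
\]
with $C_1$ independent of $\tau$. By unique continuation and finite dimensionality, $\|u\|^2\le C_2\int_{1<|x|<2}|u|^2$ on $\mathcal U$. Hence for large $\tau$ the left side absorbs $C_1\|u\|^2$, and it also controls the integral over $|x|<1$.
\end{proof}

Consider functions depending on a parameter $R$ that runs through a sequence tending to infinity. We call $f=f_R$ \emph{admissible} if
\[
\|f\|_*:=R^{-1/2}\|f\|+R^{1/2}\|Pf\|=O(1).
\]
Admissibility is preserved by bounded Fourier multipliers, and by multiplication by $\varphi(x/R)$ with $\varphi$ bounded in $C^2$. The part of an admissible $f$ with frequencies outside a fixed neighborhood of $S_k$ has norm $O(R^{-1/2})$.

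The next lemma says that scattering asymptotically preserves the direction of a wave, up to sign.

\begin{lemma}\label{comm}
Suppose $\|W\|_\infty=O(R^{-1})$ and $\|W\|_p=O(1)$. If $f,g$ are admissible and $\psi\in C_c^\infty(\R^d)$ is even, then $\langle[W,\psi(D)]f,g\rangle\to0$.
\end{lemma}

\begin{proof}
Fix a small $\epsilon>0$. Partition $S_k$ into sets $\Theta_\alpha$, each the union of a cell of diameter at most $\epsilon$ and its antipode. Call $\alpha,\beta$ neighbors if $\operatorname{dist}(\Theta_\alpha,\Theta_\beta)\le\epsilon$. We may assume that each index has at most $C_d$ neighbors. Let $f_\alpha$ be the part of $f$ with frequencies $k\xi/|\xi|\in\Theta_\alpha$, $||\xi|-k|\le\epsilon^2$, and define $g_\beta$ likewise. The remaining parts of $f$ and $g$ contribute $o(1)$.

If $\alpha,\beta$ are neighbors, then $\psi$ is within $C\epsilon$ of one constant on both Fourier supports. So these pairs contribute at most $C\epsilon R^{-1}\sum\|f_\alpha\|\|g_\beta\|\le C\epsilon$, with $C$ independent of $\epsilon$.

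For the other pairs it suffices to show that $\int|W||f_\alpha||g_\beta|\to0$ for all admissible $f,g$. We treat the two antipodal halves of $f_\alpha$ separately. The frequencies of one half have the form $\xi=\zeta+se$, where $e$ is a fixed unit vector pointing to the cell, $\zeta\in S_k$ is within $\epsilon/4$ of the cell, and $||\xi|^2-E|\asymp|s|$. Hence this half equals $\int e^{ise\cdot x}(\cX F_s)(kx)\,ds$, where
\[
\int\|F_s\|ds\le\Big(\int\frac{ds}{R^{-1}+Rs^2}\Big)^{1/2}\Big(\int(R^{-1}+Rs^2)\|F_s\|^2ds\Big)^{1/2}\le C\|f\|_* .
\]
The same holds for $g_\beta$. Choose $r$ with $p<r'<\frac{d+2}2$. Then \eqref{Tao} gives $\|f_\alpha g_\beta\|_r=O(1)$, while $\|W\|_{r'}\le\|W\|_\infty^{1-p/r'}\|W\|_p^{p/r'}\to0$. Since $\epsilon$ was arbitrary, the lemma follows.
\end{proof}

Fix a real $\vartheta\in C_c^\infty(\R^d)$ equal to $1$ on $B(0,7)$. Given $\delta>0$ and $\omega\in\R^d$, put
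\[
W_\omega=\vartheta\big((D-2\omega)/\delta\big)W .
\]

\begin{lemma}\label{bessel}
We have $\|W_\omega\|_r\le C_d\|W\|_r$ for $1\le r\le\infty$. If $\Omega$ is a $\delta$-separated set, then
\[
\sum_{\omega\in\Omega}\|W_\omega\|^2\le C_d\|W\|^2,\qquad\sum_{\omega\in\Omega}\|W_\omega\|_p^{d+1}\le C_d\|W\|_p^{d+1}.
\]
\end{lemma}

\begin{proof}
The first bound is Young's inequality. The second holds because the multipliers have bounded overlap. By interpolation, $W\mapsto(W_\omega)$ maps $L^p$ to $\ell^{\max(p,p')}(L^p)$, and $\max(p,p')\le d+1$.
\end{proof}

\section{Decay of determinants for a class of linear systems}

Let $\lambda\in C_c^\infty(\R^n)$ be real and equal to $\sqrt{k^2-|\eta|^2}$ for $|\eta|\le k/2$. Put $\Lambda=\lambda(D_y)$. Let $\Pi$ be the Fourier projection in $y$ onto a ball centered at $0$ of radius at most $k/2$, and let
\[
(\cE\phi)(t,\cdot)=e^{it\Lambda}\Pi\phi,\qquad\phi\in L^2(\R^n).
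\]
When $k=1$, the operator $\cE$ is $\cX$ composed with a bounded map, so \eqref{FS} holds with $\cE$ in place of $\cX$.

\begin{lemma}\label{HS}
Let $k=1$ and $n\le2$, and let $I$ be a bounded interval. The bilinear form $(\phi,\phi')\mapsto\int_{I\times\R^n}c\,\cE\phi\,\cE\phi'$ has Hilbert--Schmidt norm at most $C|I|^{\frac12-\frac n4}\|c\|_{L^2(I\times\R^n)}$.
\end{lemma}

\begin{proof}
Extend $c$ by zero outside $I\times\R^n$. In Fourier variables the kernel of the form is a constant times $\hat c(-\lambda(\eta)-\lambda(\eta'),-\eta-\eta')$, restricted to a subset of $|\eta|,|\eta'|\le\frac12$.

Fix $\zeta=\eta+\eta'$. The function $\varphi(\eta)=\lambda(\eta)+\lambda(\zeta-\eta)$ is defined on a convex set symmetric about $\zeta/2$, is even about that point, and has Hessian at most $-2$. So $-\partial_r\varphi\ge2r$ along rays from $\zeta/2$. For $n\le2$ it follows that the preimage of an interval of length $|I|^{-1}$ has measure at most $C|I|^{-n/2}$.

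If $h\in L^2(\R)$ is supported in $I$, then $\sum_{J}\sup_J|\hat h|^2\le C|I|\|h\|^2$, where $J$ runs over a tiling of $\R$ by intervals of length $|I|^{-1}$. To see this, translate $I$ to the origin and apply the Sobolev inequality on each $J$. Thus $\int|\hat h(-\varphi(\eta))|^2d\eta\le C|I|^{1-n/2}\|h\|^2$. Apply this to the partial Fourier transform of $c$ in $y$ and integrate in $\zeta$.
\end{proof}

Let $I$ be a compact interval of length $T$ and $\Omega$ a finite set. For $\omega\in\Omega$, let $b_\omega$ be a real and $c_\omega$ a complex bounded function on $I\times\R^n$. We study the real-linear system
\begin{equation}\label{sys}
(D_t-\Lambda)w_\omega=-\frac1{2k}\Pi\big(b_\omega w_\omega+c_\omega\overline{w_\omega}\big),\qquad w_\omega(t)\in\Pi L^2(\R^n),\quad\omega\in\Omega .
\end{equation}
These are ordinary differential equations in a Hilbert space. On a real space of solutions we have the quadratic forms $G_t(w)=\sum_\omega\|w_\omega(t)\|^2$. Ratios of their determinants do not depend on the choice of a basis.

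\begin{proposition}\label{det}
Suppose $\|b_\omega\|_p^p+\|c_\omega\|_p^p\le M$ for all $\omega$. On an $N$-dimensional real space of solutions, let $\mathcal D=\log(\det G_{\min I}/\det G_{\max I})$. Then
\begin{equation}\label{d1}
\mathcal D\le\frac{C_d}{k}N^{1-\frac1{d+1}}(k+M)^{1-\frac1p}\Big(\sum_\omega\|c_\omega\|_p^{d+1}\Big)^{\frac1{d+1}} .
\end{equation}
If $d\le3$, then also
\begin{equation}\label{d2}
\mathcal D\le\frac{C_d}{k}N^{\frac12}(k+M)^{\frac n4}\Big(T^{1-\frac n2}\sum_\omega\|c_\omega\|^2\Big)^{\frac12}.
\end{equation}
\end{proposition}

\begin{proof}
Rescaling to $k=1$ replaces $T$, $M$, $\|c_\omega\|_p^p$, $\|c_\omega\|^2$ by $kT$, $M/k$, $k^{-1}\|c_\omega\|_p^p$, $k^{d-4}\|c_\omega\|^2$. Both inequalities are invariant, so we assume $k=1$. Constants in this proof depend only on $d$.

\emph{Step 1: subdivision.} Let $\epsilon=\epsilon(d)$ be small and $J=\lceil1+3M/\epsilon\rceil$. Let $\pi_\omega$ be the sum of the three probability measures on $I$ with densities proportional to
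\[
1,\qquad\int(|b_\omega|^p+|c_\omega|^p)dy,\qquad\int|c_\omega|^pdy ,
\]
where a density that vanishes identically is replaced by $1$. Cut $I$ at points $t_{\omega,0}<\dots<t_{\omega,J}$ into $J$ intervals of equal $\pi_\omega$-measure. The forms $G^i(w)=\sum_\omega\|w_\omega(t_{\omega,i})\|^2$ are positive definite by uniqueness for \eqref{sys}, and
\[
\mathcal D=\sum_{i=1}^J\log(\det G^{i-1}/\det G^i).
\]
Fix $i$, put $I_\omega=[t_{\omega,i-1},t_{\omega,i}]$, and take a $G^i$-orthonormal basis $w^1,\dots,w^N$. Since $b_\omega$ is real, $\frac d{dt}\|w_\omega\|^2=\operatorname{Im}\int c_\omega\overline{w_\omega}^2dy$. As $\log\det X\le\tr X-N$ for positive matrices $X$, the $i$th term of $\mathcal D$ is at most
\[
\Sigma_i=\Big|\sum_{j,\omega}\int_{I_\omega\times\R^n}\overline{c_\omega}\,(w^j_\omega)^2\Big| .
\]

\emph{Step 2: expansion in free waves.} For $m\ge0$, cut $I_\omega$ into $2^m$ intervals $I_{\omega m\nu}$ of equal $\pi_\omega$-measure. On each of them $\int(|b_\omega|^p+|c_\omega|^p)\le\epsilon2^{-m}$.

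Let $w$ be a solution and $\tilde w_\omega(t)=e^{-it\Lambda}w_\omega(t)$. Approximate $\tilde w_\omega$ on each $I_{\omega m\nu}$ by its value at the right endpoint, and take differences of consecutive approximations. This gives
\begin{equation}\label{exp}
w_\omega=\sum_{m\ge0}\sum_\nu1_{I_{\omega m\nu}}\cE\phi_{\omega m\nu}\qquad\text{on }I_\omega\times\R^n,
\end{equation}
with convergence in $L^\infty_tL^2_y$. The term with $m=0$ has $\phi=\tilde w_\omega(t_{\omega,i})$. For $m\ge1$, the vector $\phi_{\omega m\nu}$ is zero if $I_{\omega m\nu}$ is a right half of its parent. Otherwise it is minus the increment of $\tilde w_\omega$ over the sibling interval $I'$. In that case \eqref{sys}, the dual Stein--Tomas inequality and H\"older's inequality give
\begin{equation}\label{phi}
\|\phi_{\omega m\nu}\|\le C(\epsilon2^{-m})^{1/p}\|w_\omega\|_{L^q(I'\times\R^n)} .
\end{equation}
By Bernstein's inequality, $\|w_\omega\|_{L^q(I_\omega\times\R^n)}$ is finite and \eqref{exp} converges in $L^q$. From \eqref{FS}, \eqref{exp} and \eqref{phi},
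\[
\|w_\omega\|_{L^q(I_\omega\times\R^n)}\le C\|w_\omega(t_{\omega,i})\|+C\epsilon^{1/p}\|w_\omega\|_{L^q(I_\omega\times\R^n)} .
\]
We fix $\epsilon$ so that the last term can be absorbed. Then \eqref{phi} and H\"older's inequality in $\nu$ yield
\[
\sum_{\omega,\nu}\|\phi_{\omega m\nu}\|^2\le C2^{-2m/p}2^{m(1-2/q)}G^i(w)=C2^{-m/p}G^i(w).
\]
Let $\Phi_m:\mathbb C^N\to\bigoplus_{\omega,\nu}L^2(\R^n)$ be the complex-linear map sending the $j$th basis vector to the family $(\phi_{\omega m\nu})_{\omega,\nu}$ of $w^j$. Splitting vectors into real and imaginary parts, we obtain
\begin{equation}\label{Phi}
\|\Phi_m\|\le C2^{-m/(2p)} .
\end{equation}

\emph{Step 3: proof of \eqref{d1}.} Let $K_m=\bigoplus_{\omega,\nu}\cE^*1_{I_{\omega m\nu}}|c_\omega|\cE$. By \eqref{FS}, and since $d+1=2p$,
\[
\|K_m\|_{\fS^{d+1}}^{d+1}\le C\sum_\omega\|c_\omega\|_{L^p(I_\omega\times\R^n)}^{2p}\le CJ^{-2}\sum_\omega\|c_\omega\|_p^{d+1}.
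\]
The triangle inequality in $L^2(|c_\omega|)$ gives $\Sigma_i^{1/2}\le\sum_m(\tr\Phi_m^*K_m\Phi_m)^{1/2}$. Since $\Phi_m$ has rank at most $N$,
\[
\tr\Phi_m^*K_m\Phi_m\le\|\Phi_m\|^2N^{1-\frac1{d+1}}\|K_m\|_{\fS^{d+1}} .
\]
Hence $\Sigma_i\le CN^{1-\frac1{d+1}}J^{-1/p}\big(\sum_\omega\|c_\omega\|_p^{d+1}\big)^{\frac1{d+1}}$. Summing over $i$ proves \eqref{d1}.

\emph{Step 4: proof of \eqref{d2}.} Insert \eqref{exp} in both factors of $(w^j_\omega)^2$, and consider levels $m\ge m'$. Each $I_{\omega m\nu}$ lies in a single $I_{\omega m'\nu'}$. Let $\Phi_{\omega m\nu}$ denote the corresponding component of $\Phi_m$. We have
\[
\Big\|\sum_j\phi^j_{\omega m\nu}\otimes\phi^j_{\omega m'\nu'}\Big\|\le\|\Phi_{\omega m\nu}\|_{\fS^2}\|\Phi_{m'}\|,
\]
and $|I_{\omega m\nu}|\le3T/J$. By Lemma \ref{HS} and the Cauchy--Schwarz inequality in $(\omega,\nu)$, these two levels contribute at most
\[
C\Big((T/J)^{1-\frac n2}\sum_\omega\|c_\omega\|^2_{L^2(I_\omega\times\R^n)}\Big)^{1/2}\|\Phi_m\|_{\fS^2}\|\Phi_{m'}\|
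\]
to $\Sigma_i$. By \eqref{Phi}, the last two factors are at most $CN^{1/2}2^{-(m+m')/(2p)}$, which is summable in $m,m'$. The Cauchy--Schwarz inequality in $i$ now gives \eqref{d2}.
\end{proof}

\section{Proof of Theorem \ref{main1}}

Fix finitely many positive eigenvalues $E=k^2$. For each, fix a real space $\mathcal U_E$ of real eigenfunctions, of finite dimension $N_E\ge1$. Take $s=d+1$ for the proof of \eqref{b1} and $s=2$ for that of \eqref{b2}. It suffices to bound
\[
\cN=\sum_Ek^sN_E .
\]
Let $k_*=\max k$, and fix $B>A$ and $a_1>a$. Choose $a_0$ with $|V|\le a_0/|x|$, and $\tau$ such that Lemma \ref{obs} holds for every $\mathcal U_E$.

We use three parameters, chosen in this order: a power of two $L\ge32$, a small $\delta>0$, and a large $R$. The constants $c,C$ may depend on the data just fixed, but not on $L,\delta,R$. The constants $C_L$ may also depend on $L$, and $C_d$ depends only on $d$. The symbol $o(1)$ refers to $R\to\infty$ with $L,\delta$ fixed.

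\subsection*{Choice of the scales}
Let $\mu(\rho)=\int_{|x|<\rho}|V|^p$. On $\mathcal U_E$ consider the positive definite form
\[
Q_\rho^E(u)=\rho^{-1}\int_{|x|<\rho}(|x|/\rho)^\tau|u|^2 .
\]
We have $Q^E_\rho(u)\le\rho^{-1}\|u\|^2$, and $\mu(\rho)\le B\log\rho$ for large $\rho$. Therefore the continuous function
\[
\Psi(\rho)=\sum_Ek^s\log\det Q^E_\rho+\frac{\cN}{4}\Big(\log\rho+\frac{\mu(\rho)}B\Big)
\]
tends to $-\infty$. So there is a sequence $R\to\infty$ such that $\Psi(\rho)\le\Psi(R)$ for all $\rho\ge R$. From now on $R$ belongs to this sequence. For every $L$,
\begin{equation}\label{drop}
\sum_Ek^s\log\frac{\det Q_R^E}{\det Q^E_{8LR}}\ge\frac{\cN}{4}X,\qquad X:=\log L+\frac{\mu(8LR)-\mu(R)}{B}.
\end{equation}
On the other hand,
\begin{equation}\label{mono}
Q^E_\rho\ge(\rho/R)^{-\tau-1}Q_R^E\qquad(\rho\ge R).
\end{equation}
Thus the eigenvalues of $Q^E_{8LR}$ relative to $Q^E_R$ are bounded below, while by \eqref{drop} a weighted sum of their logarithms is at most $-\cN X/4$. It follows that
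\begin{equation}\label{apriori}
Q^E_{8LR}\le C_LQ^E_R,\qquad\mu(8LR)-\mu(R)\le C_L .
\end{equation}
In particular $W=V1_{\{R\le|x|\le8LR\}}$ satisfies the hypotheses of Lemma \ref{comm}.

\subsection*{Reduction to the system \eqref{sys}}
Fix $E$, and let $u\in\mathcal U_E$ with $Q_R^E(u)=1$. All estimates below are uniform in such $u$, because Lemma \ref{comm} applies to arbitrary sequences.

Let $\chi$ be a smooth function of $x/R$, equal to $1$ on $\{\frac32R\le|x|\le4LR\}$ and supported in $\{R\le|x|\le5LR\}$. Put $f=\chi u$ and $F=[P,\chi]u$. By \eqref{apriori} and interior estimates,
\[
Pf=-Wf+F,\qquad\|f\|_*+R^{1/2}\|F\|\le C_L .
\]

Let $\Omega_E\subset S_k$ be maximal among $\delta$-separated sets that are symmetric under $\omega\mapsto-\omega$. For small $\delta$ the union of all the $\Omega_E$ is $\delta$-separated. Choose real $\psi_\omega\in C_c^\infty(B(\omega,2\delta))$, $\omega\in\Omega_E$, with $\psi_{-\omega}(\xi)=\psi_\omega(-\xi)$ and $\sum\psi_\omega^2\le1$, with equality near $S_k$. Put $v_\omega=\psi_\omega(D)f$. Then
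\[
v_{-\omega}=\overline{v_\omega},\qquad\sum_\omega\|v_\omega\|_*^2\le C_L .
\]
If $\varphi\in C_c^\infty$ is fixed, then $\varphi(x/R)f$ is admissible and $[\varphi(x/R),\psi_\omega(D)]=O(R^{-1})$. Hence
\begin{equation}\label{parseval}
\sum_\omega\|\varphi(x/R)v_\omega\|^2=\|\varphi(x/R)f\|^2+o(R).
\end{equation}

When working with $v_\omega$ we use orthogonal coordinates $(t,y)$ with $t=x\cdot\omega/k$, and dual coordinates $(\xi_1,\eta)$. Let $0\le\kappa_1\le\kappa_0\le1$ be smooth functions of $y/R$ with these properties:
\begin{itemize}
\item $\kappa_0=1$ for $|y|\le9R$, and $\kappa_0$ is supported in $|y|\le10R$;
\item $\kappa_1=1$ for $2R\le|y|\le9R$, and $\kappa_1$ is supported in $\frac74R\le|y|\le10R$.
\end{itemize}
Let $I_0=[2R,LR]$ and $I_1=[0,16R]$. Both tubes $I_l\times\operatorname{supp}\kappa_l$ lie in $\{\frac74R\le|x|\le2LR\}$, at distance at least $R/4$ from $\operatorname{supp}F$.

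In \eqref{sys}, take $\Pi$ to be the projection onto $|\eta|\le3\delta$, and
\[
b_\omega=W1_{\{|y|\le10R\}},\qquad c_\omega=W_\omega1_{\{|y|\le10R\}} .
\]
Both are bounded by $C/R$. For large $R$ they are bounded by $C/(LR)$ where $t\ge LR/2$, because $W_\omega$ is the convolution of $W$ with a Schwartz function independent of $R$ whose $L^1$ norm is $C_d$.

\begin{lemma}\label{red}
Let $(\kappa,I)$ be $(\kappa_0,I_0)$ or $(\kappa_1,I_1)$. Let $w_\omega$ solve \eqref{sys} on $I$ with $w_\omega(16R)=\Pi\kappa v_\omega(16R)$. Then
\[
\sum_{\omega\in\Omega_E}\sup_{t\in I}\|w_\omega(t)-\kappa v_\omega(t)\|^2\le C_L\delta^2+o(1).
\]
\end{lemma}

\begin{proof}
Fix $\omega$, and write $v=v_\omega$ and $z=\Pi\kappa v$. On the Fourier support of $v$,
\[
|\xi|^2-E=(\xi_1-\lambda(\eta))(\xi_1+\lambda(\eta)),\qquad\xi_1+\lambda(\eta)=2k+O(\delta),\qquad\nabla\lambda(\eta)=O(\delta).
\]
In particular $\sup_t\|v(t)\|^2\le2\|v\|\|(D_t-\Lambda)v\|\le C\|v\|_*^2$. Since $v(t)$ has frequencies in $|\eta|\le2\delta$, we get $\sup_t\|\kappa v(t)-z(t)\|=o(1)$.

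Next, $[\Lambda,\kappa]=-i\nabla\kappa\cdot(\nabla\lambda)(D_y)+O(R^{-2})$ in operator norm. Also $Pv=-\psi_\omega(D)Wf+\psi_\omega(D)F$, and on the tube the last term is smaller than any power of $R^{-1}$. Therefore, on $I$,
\begin{equation}\label{zeq}
(D_t-\Lambda)z=-\frac1{2k}\Pi\kappa\psi_\omega(D)Wf+e,\qquad\int_I\|e(t)\|dt\le C_L\delta\|v\|_*+o(1).
\end{equation}
Put $r=\kappa\psi_\omega(D)Wf-b_\omega z-c_\omega\bar z$. We claim that
\begin{equation}\label{claim}
\sup_{t\in I}\Big\|\int_{16R}^te^{-it'\Lambda}\Pi r(t')dt'\Big\|=o(1).
\end{equation}
By duality we must show that $\langle r,1_{I'}\cE\phi\rangle\to0$ for arbitrary intervals $I'\subset I$ and unit vectors $\phi$, both depending on $R$. We have $\|r\|_{L^2(I\times\R^n)}=O(R^{-1/2})$. So smoothing $1_{I'}$ within distance $\epsilon R$ of its endpoints changes the pairing by $O(\epsilon^{1/2})$. It is thus enough to test against $g=\varphi(t/R)\cE\phi$, with $\varphi$ in a bounded subset of $C_c^\infty$ and $g$ supported in $t\in I$.

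The function $\kappa g$ is admissible. Up to an error of norm $o(R^{1/2})$, its Fourier support lies in $B(\omega,5\delta)$. So we may replace $\psi_\omega$ by the even function $\psi_\omega+\psi_{-\omega}$, and Lemma \ref{comm} gives
\[
\langle\psi_\omega(D)Wf,\kappa g\rangle=\langle W(v+\bar v),\kappa g\rangle+o(1).
\]
Up to an error of $L^1$ norm $o(R)$, the product $\kappa vg$ has Fourier support in $B(2\omega,7\delta)$. Hence
\[
\langle W\bar v,\kappa g\rangle=\langle W,\kappa vg\rangle=\langle W_\omega,\kappa vg\rangle+o(1)=\langle c_\omega\bar z,g\rangle+o(1).
\]
Also $\langle Wv,\kappa g\rangle=\langle b_\omega z,g\rangle+o(1)$. This proves \eqref{claim}.

By \eqref{zeq} and \eqref{claim}, $z$ satisfies the Duhamel form of \eqref{sys} up to an error of norm at most $C_L\delta\|v\|_*+o(1)$, uniformly on $I$. Gronwall's inequality gives the same bound for $z-w_\omega$. Now square and sum over $\omega$.
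\end{proof}

\subsection*{Comparison of the quadratic forms}
Let $w=(w_\omega)$ be the solution in Lemma \ref{red} for $(\kappa_0,I_0)$. It depends real-linearly on $u$, so $G^E_t(u)=\sum_\omega\|w_\omega(t)\|^2$ is a quadratic form on $\mathcal U_E$. We show that, for $\delta$ small in terms of $L$ and for $R$ large,
\begin{equation}\label{compare}
G^E_{16R}\ge cQ^E_R,\qquad G^E_{LR}\le CQ^E_{8LR}.
\end{equation}

Let $Q^E_R(u)=1$. By \eqref{mono} and Lemma \ref{obs} with $\rho=4R$, we have $\int_{4R<|x|<8R}|u|^2\ge cR$. Apply \eqref{parseval} with a cutoff equal to $1$ on this shell and supported in $3R<|x|<9R$. Since $|v_{-\omega}|=|v_\omega|$, the regions $t\ge0$ carry half of the sum. In such a region every point of the larger shell has $t\ge2R$ or $|y|\ge2R$. Thus
\[
cR\le\sum_\omega\int_{2R}^{16R}\|\kappa_0v_\omega(t)\|^2dt+\sum_\omega\int_0^{16R}\|\kappa_1v_\omega(t)\|^2dt+o(R).
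\]
On $[0,16R]$ the Gronwall constant of \eqref{sys} is independent of $L$ and $\delta$. Use Lemma \ref{red} for both pairs, together with $\kappa_1\le\kappa_0$. We obtain
\[
c\le G^E_{16R}(u)+C_L\delta^2+o(1).
\]
On $[LR/2,LR]$ the Gronwall constant is again independent of $L$ and $\delta$, so $G^E_{LR}\le CG^E_t$ there. Average over $t$. Then use Lemma \ref{red}, and \eqref{parseval} with a cutoff equal to $1$ on $LR/2\le|x|\le2LR$ and supported in $LR/4\le|x|\le4LR$. This gives
\[
G^E_{LR}(u)\le CQ^E_{8LR}(u)+C_L\delta^2+o(1).
\]
Since $Q^E_{8LR}(u)\ge(8L)^{-\tau-1}$, both parts of \eqref{compare} follow. In particular $u\mapsto w$ is injective.

\subsection*{End of the proof}
Let $T\in\{16R,32R,\dots,LR/2\}$. Put $W^T=V1_{\{T/2\le|x|<4T\}}$ and $\mu_T=\|W^T\|_p^p$. Each tube $\{T\le t\le2T,\ |y|\le10R\}$ lies in $\{T\le|x|\le3T\}$. On it $W=W^T$, and $W_\omega-(W^T)_\omega$ is smaller than any power of $R^{-1}$. For large $R$ we have $|W^T|\le2a_1/T$. Taking norms over $[T,2T]\times\R^n$, Lemma \ref{bessel} shows that for large $R$
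\[
\|b_\omega\|_p^p+\|c_\omega\|_p^p\le C_d(B+\mu_T),\qquad\sum_E\sum_{\omega\in\Omega_E}\|c_\omega\|_p^{d+1}\le C_d(B+\mu_T)^2,
\]
and, if $d\le3$,
\[
T^{1-\frac n2}\sum_E\sum_{\omega\in\Omega_E}\|c_\omega\|^2\le C_d\,a_1^{\frac{3-d}2}(B+\mu_T).
\]
Apply Proposition \ref{det} on $[T,2T]$ for each $E$, multiply by $k^s$, and use H\"older's inequality in $E$. The result is
\[
\sum_Ek^s\log\frac{\det G^E_T}{\det G^E_{2T}}\le C_d\,\Gamma\Big(1+\frac{\mu_T}B\Big),
\]
where
\[
\Gamma=\begin{cases}\cN^{1-\frac1s}(k_*+B)^{1-\frac1p}B^{\frac1p},&s=d+1,\\[3pt]
\cN^{\frac12}a_1^{\frac{3-d}4}(k_*+B)^{\frac n4}B^{\frac12},&s=2,\ d\le3.\end{cases}
\]
We have $\sum_T\mu_T\le3(\mu(8LR)-\mu(R))$. Summing over $T$ and using \eqref{drop} and \eqref{compare}, we arrive at
\[
\tfrac14\cN X\le C_d\Gamma X+C .
\]
Here $X\ge\log L$, and $C$ does not depend on $L$. Since $L$ is arbitrary, $\cN\le4C_d\Gamma$.

For $s=d+1$ we have $k_*\le\cN^{1/s}$, so
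\[
\cN^{1/s}\le C_d(\cN^{1/s}+B)^{1-1/p}B^{1/p}.
\]
Hence $\cN^{1/s}\le C_dB$, and letting $B\downarrow A$ proves \eqref{b1}. In particular $k_*\le C_dA$. For $s=2$ we then get $\cN\le C_da_1^{(3-d)/2}B^{(d+1)/2}$. Letting $a_1\downarrow a$ and $B\downarrow A$ proves \eqref{b2}.\qed

\section{Proof of Theorem \ref{main2}}

Write $E_j=k_j^2$ with $0<k_1<\dots<k_N$. Let $\theta_j\in\R$ and $\beta>0$, to be chosen at the end. For $\ell\ge1$ put
\[
e_j=e^{i(k_jt+\theta_j)},\qquad c_j=\operatorname{Re}e_j,\qquad\varrho=(\ell^2+t^2+\beta^4|y|^4)^{1/2}.
\]
Let $\mathcal B$ be the space of real functions with $\|f\|_{\mathcal B}=\|\varrho^{5/4}f\|_\infty<\infty$. Constants written $C$ or $O(\cdot)$ may depend on the $k_j$, $\theta_j$ and $\beta$, but not on $\ell$.

The following lemma solves $N$ Helmholtz equations without loss of decay, using one additional unknown function.

\begin{lemma}\label{inv}
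There is a linear map $(f_1,\dots,f_N)\mapsto(Z,z_1,\dots,z_N)$ on $\mathcal B^N$ such that
\[
(-\Delta-E_j)z_j+Zc_j=f_j\qquad(1\le j\le N)
\]
and $\|Z\|_{\mathcal B}+\sum_j(\|z_j\|_{\mathcal B}+\|\nabla z_j\|_{\mathcal B})\le C\sum_j\|f_j\|_{\mathcal B}$.
\end{lemma}

\begin{proof}
Let $\epsilon>0$ be small. Choose real $\psi_j\in C_c^\infty$ supported in $\{||\xi|-k_j|\le\epsilon,\ \xi_1\ge-\epsilon\}$, with $\psi_j(\xi)+\psi_j(-\xi)=1$ near $S_{k_j}$. Define successively
\[
g_j=f_j-(Z_1+\dots+Z_{j-1})c_j,\qquad\gamma_j=\psi_j(D)g_j,\qquad Z_j=4\operatorname{Re}(e_j\gamma_j),
\]
and put $Z=\sum_jZ_j$. For $l\le j$,
\[
Z_jc_l=2\operatorname{Re}(e_je_l\gamma_j)+2\operatorname{Re}(e_j\overline{e_l}\gamma_j).
\]
The factors in front of $\gamma_j$ increase $\xi_1$ by $\sigma=k_j\pm k_l\ge0$. If $\sigma>0$ and $\epsilon$ is small, the shifted frequencies satisfy
\[
|\xi|^2\ge(k_j-\epsilon)^2-2\epsilon\sigma+\sigma^2>(k_j+\epsilon)^2,
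\]
so they stay away from $S_{k_l}$. The only term with $\sigma=0$ is $2\operatorname{Re}\gamma_j$, for $l=j$. Its Fourier transform agrees with that of $g_j$ near $S_{k_j}$. Consequently
\[
f_l-Zc_l=g_l-\sum_{j\ge l}Z_jc_l
\]
has no frequencies in a fixed neighborhood of $S_{k_l}$.

Let $m_l$ be a smooth real radial function equal to $(|\xi|^2-E_l)^{-1}$ outside this neighborhood. Put $z_l=m_l(D)(f_l-Zc_l)$. The kernels of $\psi_j(D)$, $m_l(D)$ and $\nabla m_l(D)$ are integrable against every polynomial weight. Since $\varrho(x)\le C\varrho(x')(1+|x-x'|)^2$, these operators are bounded in the norm of $\mathcal B$, uniformly in $\ell$.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{main2}]
Let $w=\varrho^{-d}\in L^2(\R^d)$ and $h=\partial_t\log w$. By homogeneity,
\[
|h|\le d\varrho^{-1},\qquad|\Delta w/w|\le C_d(\beta^2\varrho^{-1}+\varrho^{-2}),
\]
\[
\nabla\log w=O(\varrho^{-1/2}),\qquad\nabla h=O(\varrho^{-3/2}),\qquad|\partial_th|+|\Delta h|=O(\varrho^{-2}).
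\]
We look for $V=\Delta w/w+Y$ and eigenfunctions $u_j=w(c_j+v_j)$. The equation $Hu_j=E_ju_j$ becomes
\begin{equation}\label{veq}
(-\Delta-E_j)v_j+Yc_j+2k_jh\sin(k_jt+\theta_j)=2\nabla\log w\cdot\nabla v_j-Yv_j .
\end{equation}
As a first approximation take
\[
Y^0=-4hS(t),\qquad S(t)=\sum_{l=1}^Nk_l\sin(2k_lt+2\theta_l).
\]
Then $Y^0c_j+2k_jh\sin(k_jt+\theta_j)=hT_j(t)$, where $T_j$ is a real trigonometric polynomial. Its frequencies are among $\pm(2k_l+k_j)$, and $\pm(2k_l-k_j)$ with $l\ne j$. None of these equals $\pm k_j$. So there is a real trigonometric polynomial $U_j$ with $U_j''+E_jU_j=T_j$.

Put $Y=Y^0+Z$ and $v_j=hU_j+z_j$. Then \eqref{veq} reads $(-\Delta-E_j)z_j+Zc_j=F_j$, where
\[
F_j=U_j\Delta h+2U_j'\partial_th+2\nabla\log w\cdot\nabla(hU_j+z_j)-(Y^0+Z)(hU_j+z_j).
\]
Consider the unit ball of the norm $\|Z\|_{\mathcal B}+\sum_j(\|z_j\|_{\mathcal B}+\|\nabla z_j\|_{\mathcal B})$. On this ball $F_j=O(\varrho^{-3/2})$, and $\varrho\ge\ell$. Hence $\|F_j\|_{\mathcal B}\le C\ell^{-1/4}$, and $F_j$ has Lipschitz constant at most $C\ell^{-1/2}$. For large $\ell$, Lemma \ref{inv} and the contraction principle give a solution.

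Since $v_j=O(\ell^{-1})$, the function $u_j$ is nonzero and square integrable. The potential is real and satisfies
\begin{equation}\label{Vb}
|V|\le C_d\,\frac{\beta^2+|S(t)|}{\varrho}+O(\varrho^{-5/4}).
\end{equation}
Thus \eqref{IJ} holds, $u_j\in H^2$, and each $E_j$ is an eigenvalue.

It remains to estimate $A(V)$. We have $\varrho^{-5/4}\in L^p(\R^d)$ and
\[
\int_{\R^n}\varrho^{-p}dy=C_d\,\beta^{-n}(\ell^2+t^2)^{-1/2}.
\]
Let $\mathcal M$ be the mean value of the almost periodic function $|S|^p$. It is also its logarithmic mean. Since $2p-n=2$, \eqref{Vb} gives
\begin{equation}\label{Ab}
A(V)\le C_d(\beta^2+\beta^{-n}\mathcal M).
\end{equation}
For independent uniformly distributed phases, Khintchine's inequality shows that the expectation of $|S(t)|^p$ is at most $C_d(\sum E_j)^{p/2}$ for each $t$. So some choice of phases has $\mathcal M\le C_d(\sum E_j)^{p/2}$. Taking $\beta^4=\sum E_j$ in \eqref{Ab} proves the first assertion.

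Finally let $d=2$, $k_j=1+j/N$ and $\theta_j=0$. In this paragraph the constants are absolute. Summation by parts gives $|S(t)|\le C\min(N,|\sin(t/N)|^{-1})$. As $p=\frac32$, it follows that $\mathcal M\le CN^{1/2}$. With $\beta=N^{1/6}$, \eqref{Ab} gives $A(V)\le CN^{1/3}$. Since $\limsup_{|x|\to\infty}|x|/\varrho\le1$, \eqref{Vb} gives $a(V)\le CN$.
\end{proof}

\end{document}
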